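# The Koecher principle in higher rank: a resolution of the Miatello–Wallach conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miatello and Wallach conjectured in 1989 that, for irreducible lattices in real rank at least two, moderate growth is redundant in the definition of an automorphic form. We determine exactly the commensurability classes of lattices for which this is true. It holds for $SL_n(\mathbb Z)$, $n\ge3$, and for all lattices outside an explicit list. It fails for every class on that list, and in particular for $Sp_{2n}(\mathbb Z)$ and $G_2(\mathbb Z)$. We also prove the Koecher principle for quaternionic modular forms on $G_2$ and $SO(4,N)$, the cases left open by Narita.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre, no compact factors, and real rank $r\ge2$. Let $K$ be a maximal compact subgroup and $\Gamma$ an irreducible nonuniform lattice.

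**Conjecture** (Miatello–Wallach [MW, p. 415]). Every smooth, $K$-finite, $Z(\mathfrak g)$-finite function $F$ on $\Gamma\backslash G$ has moderate growth, that is, $|F(g)|\le C\|g\|^c$.

The best previous results are the following.

- For holomorphic Hilbert and Siegel modular forms this is the Götzky–Koecher principle [Ko].
- Miatello and Wallach proved the conjecture for $SO(n,1)$ over totally real fields other than $\mathbb Q$.
- Miller and Trinh [MT] treated spherical eigenfunctions for $SL_3(\mathbb Z)$ with generic parameter, assuming that the terms of the Fourier expansion are bounded.
- Narita [Na] treated forms generating quaternionic discrete series on $F_4,E_6,E_7,E_8$, and earlier on $Sp(1,q)$. His theorem excludes $G_2$ and $SO(4,N)$.

To my knowledge the conjecture was not known for any nonuniform lattice in a simple group, and no counterexample was known.

By Margulis's arithmeticity theorem [Mar], $\operatorname{Ad}\Gamma$ is arithmetic in a $\mathbb Q$-simple group $\mathbf G$ with $\mathbf G(\mathbb R)^0=\operatorname{Ad}G$. Let $\Sigma$ be the restricted root system of $G$, with the convention $B_2=C_2$.

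**Definition.** $\Gamma$ is *exceptional* if $G$ is simple and one of the following holds:

- $\Sigma$ has type $G_2$;
- $\Sigma$ has type $C_r$ or $BC_r$, and the parabolic subgroup normalizing the highest root space has a conjugate defined over $\mathbb Q$.

**Theorem A.**

1. If $\Gamma$ is not exceptional, the conjecture holds for $\Gamma$.
2. If $\Gamma$ is exceptional, the conjecture fails for a subgroup $\Gamma'$ of finite index. If $G/K$ is Hermitian, or $G$ is split of type $G_2$, one can take $\Gamma'=\Gamma$.

So the conjecture holds throughout a commensurability class if and only if the class is not exceptional. Part 1 covers every $G$ that is not simple. It also covers all lattices in $SL_n(\mathbb R)$ and $SL_n(\mathbb C)$ for $n\ge3$, in $SO(p,q)$ for $p,q\ge3$, and in the split, complex and quaternionic forms of $F_4,E_6,E_7,E_8$. Within the exceptional classes in $Sp(p,q)$, $Sp_{2r}(\mathbb C)$ and $G_2(\mathbb C)$, we do not determine which individual lattices fail.

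**Theorem B.** Let $G$ be the connected quaternionic group of type $G_2,F_4,E_6,E_7,E_8$ or $SO(4,N)$, $N\ge3$, and let $\ell\ge1$. Every smooth $K$-equivariant function $F:\Gamma\backslash G\to\operatorname{Sym}^{2\ell}\mathbb C^2$ annihilated by the Schmid operator of [Po] has moderate growth.

For orientation, here is the shape of the counterexample for $Sp_4(\mathbb Z)$. Take a Jacobi cusp form $\phi\neq0$ of even weight $k$ and index $m$. For $Z=\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$ put $T=\det\operatorname{Im}Z/\operatorname{Im}\tau$. Then form the weight $k$ Poincaré series of
$$\phi(\tau,z)\,e^{2\pi im\tau'}\,T^s\,{}_1F_1(s;2s+k-1;4\pi mT),\qquad s\gg0 .$$

**Method.** Section 3 proves a Hartogs theorem across horospheres, valid unless a certain degenerate nilpotent covector is present. Section 4 classifies these covectors. Section 5 iterates the Hartogs estimate, and Section 6 constructs the counterexamples.

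Several ideas are borrowed. Pseudoconcavity of arithmetic quotients goes back to Andreotti and Grauert. Section 3 combines the FBI transform [Sj] with viscosity techniques [CIL]. Section 4 draws on Luna's slices, Knop's work on symplectic representations, and the cyclic elements of Elashvili, Kac and Vinberg. The height in Section 5 is modelled on the Stuhler–Grayson polygon. Section 6 adapts the rank one Poincaré series of Niebur and [MW].

## 2. Notation

Write $\mathfrak g_0=\mathfrak k_0\oplus\mathfrak p_0$ for the Cartan decomposition, with involution $\theta$. We drop the subscript $0$ for complexifications and use a bar for conjugation. The Killing form $B$ identifies $\mathfrak p$ with $\mathfrak p^*$, and $\perp$ refers to $B$. Norms come from the Hermitian form $\langle X,Y\rangle=-B(X,\theta\bar Y)$. Superscripts denote centralizers. By translating $F$ on the right we may replace $K$ by any conjugate.

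Call a subalgebra *real* if it is stable under $\theta$ and conjugation. It is then reductive, its centralizer is real, and we write $\operatorname{rk}$ for its real rank. The nilpotent cone $\mathcal N\subset\mathfrak p$ has codimension $r$ and finitely many $K_{\mathbb C}$-orbits [KR]. The analogous statements hold in every real subalgebra.

Fix an Iwasawa decomposition $G=SK$, $S=N\exp\mathfrak a_0$. For $\nu\in\mathfrak a_0$ define the homomorphism $b_\nu:S\to\mathbb R$ by $b_\nu(n\exp H)=B(\nu,H)$.

Let $V_0\subset C^\infty(G)$ be a finite-dimensional right $K$-stable space. Choose a basis $v_i$ that is orthonormal for a $K$-invariant inner product, and put
$$V=U(\mathfrak g)V_0,\qquad \mathbf F(g)=\Big(\sum|v_i(g)|^2\Big)^{1/2}.$$
The function $\mathbf F$ is right $K$-invariant.

Filter $V$ by $U_j(\mathfrak g)V_0=U_j(\mathfrak s)V_0$. The support of $\operatorname{gr}V$ is a closed $K_{\mathbb C}$-stable cone $\mathcal C\subset\mathfrak p$, the associated variety. **We assume $\mathcal C\subset\mathcal N$.** This holds when $V_0$ is spanned by the $K$-translates of a $K$-finite, $Z(\mathfrak g)$-finite function.

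The filtration is good over $U(\mathfrak s)$, and characteristic varieties decrease on passing to submodules. Hence:

> **(2.1)** Each $v\in V$ is annihilated by finitely many $D\in U(\mathfrak s)$ whose principal symbols $\sigma(D)$ have no common zero outside $\mathcal C$.

Since $\mathcal C$ contains no nonzero real vector, this system is elliptic. Its solutions on $S$ are therefore real analytic.

For $0\ne\xi\in\mathcal C$, the tangent cone $C_\xi(\mathcal C)$ is the set of limits of $(\xi_k-\xi)/\varepsilon_k$ with $\xi_k\in\mathcal C$ and $\varepsilon_k\to0$. It is a closed algebraic cone in $\xi^\perp$, invariant under translation by $[\mathfrak k,\xi]$. Put
$$L_\xi=\mathfrak p^\xi\cap\mathfrak p^{\bar\xi},\qquad \Pi_\xi=(\mathbb C\xi+L_\xi)^\perp\subset\mathfrak p .$$
Since $\xi$ is nilpotent, $L_\xi$ is orthogonal to $\xi$ and $\bar\xi$.

**Definition.** $\xi$ is *degenerate for $\mathcal C$* if $\Pi_\xi\subset C_\xi(\mathcal C)$.

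A point that is degenerate for $\mathcal C$ is degenerate for any larger cone, in particular for $\mathcal N$.

## 3. A Hartogs theorem across horospheres

**Theorem 3.1.** Let $\nu\in\mathfrak a_0$ be a dominant unit vector. Suppose that no $\xi\in\mathcal C$ with $\operatorname{Re}\xi=\nu$ is degenerate for $\mathcal C$. Then there are a constant $C$ and a compact set $A_\nu\subset\{b_\nu<0\}$ such that
$$\mathbf F(g)\le C\sup_{s\in A_\nu}\mathbf F(gs)\qquad(g\in G).$$

We use the following conventions. For a smooth real function $\psi$ on a complex manifold, $\partial\psi$ is the complex linear form with $d\psi=\operatorname{Re}\partial\psi$. We say $\psi$ *touches* $u$ at $z$ if $u-\psi$ has a finite local maximum there.

Let $u_k$ be plurisubharmonic (psh) and locally uniformly bounded above. The *upper limit*
$$u(z)=\limsup_{k\to\infty,\ z'\to z}u_k(z')$$
is psh or identically $-\infty$. It has the standard stability property [CIL, §6]:

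> **(S)** Suppose $\psi$ touches $u$ at $z$, and add $|\cdot-z|^2$ to $\psi$. Along a subsequence, $u_k-\psi$ attains its maximum over a fixed ball about $z$ at points $z_k\to z$, with $u_k(z_k)\to u(z)$.

### 3.1 The flat model

Let $Y=\nu^\perp\subset\mathfrak p$, identified with its dual. Let $\xi=\nu+i\eta\in\mathcal C$, so that $\eta\in Y$ and $|\eta|=1$. Define $\pi:Y\to\xi^\perp$ by $\pi(s)=s-B(\xi,s)\nu$. Let $Q\ge0$ be a quadratic form on $Y\cap\mathfrak p_0$ whose kernel is the centralizer of $\nu$.

**Lemma 3.2.** Let $U$ be psh on $Y$, with $U(0)=0$ and
$$U(x+iy)\le-Q(x)+M\,|[x,\eta]|\,|y|+M|y|^2. \tag{3.1}$$
Suppose that $\pi(\partial\psi(Z))\in C_\xi(\mathcal C)$ whenever $\psi$ touches $U$ at $Z$. Then $\xi$ is degenerate for $\mathcal C$.

*Proof.* Let $L_0=L_\xi\cap\mathfrak p_0$, and let $Z^\flat$ be the projection of $Z$ to the real orthogonal complement of $L_0$. Fix a small $\delta>0$. The right side of (3.1) is at most an $L_0$-invariant form
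$$\psi_0=-Q(x)+\delta|x^\flat|^2+M_\delta|y|^2 .$$

Let $U_1$ be the upper regularization of $\sup_{l\in L_0}U(\cdot+l)$. It is psh and at most $\psi_0$, and by (S) it satisfies the touching hypothesis. For large $\Lambda$ put
$$v(Z)=\max_{Z'}\big(U_1(Z+Z')-\Lambda|Z'|^2\big).$$
Then $v$ is finite, semiconvex, psh and $L_0$-invariant, with $v(0)=0$ and $v\le\psi_0+\delta|Z^\flat|^2$. It also satisfies the touching hypothesis, because a translate of a function touching $v$ touches $U_1$.

With $\psi_1=\psi_0+2\delta|Z^\flat|^2$, the function $v-\psi_1$ on $Y/L_0$ has a strict maximum at $0$. Apply Jensen's lemma [CIL, Lemma A.3] and the Alexandrov–Mignot theorem [RW, Theorem 13.51]. They give a set $A\subset Y$ of positive measure on which $v$ is twice differentiable, $\partial v$ has the corresponding first-order expansion, and the quadratic Taylor term $H$ of $v$ satisfies $H\le\psi_1$. On $A$ we have $\pi(\partial v)\in C_\xi(\mathcal C)$.

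*Claim.* Let $q$ be a polynomial on $\mathfrak p$, invariant under translation by $[\mathfrak k,\xi]$, with $q(\pi\partial v)=0$ almost everywhere on $A$. Then the same holds for the derivative of $q$ in any direction of $\Pi_\xi$.

Work at a density point of the subset of $A$ where $q(\pi\partial v)=0$. The gradient $z$ of $q$ at $\pi\partial v$ lies in $[\mathfrak k,\xi]^\perp=\mathfrak p^\xi$. The gradient of $q\circ\pi$ is
$$z'=z-B(z,\nu)\xi\in\mathfrak p^\xi\cap Y .$$
Differentiating $q(\pi\partial v)=0$ shows that $z'$ lies in the radical of $H$.

Write $z'=a+ib$ with $a,b$ real. Then $H(a)=H(ib)$, and $H(ib)+H(b)\ge0$ because $v$ is psh. Therefore
$$0\le H(a)+H(b)\le-Q(a)-Q(b)+3\delta\big(|a^\flat|^2+|b^\flat|^2\big).$$
On the fixed space $\mathfrak p^\xi\cap Y$, the form $Q(a)+Q(b)$ has kernel $L_\xi$. If $\delta$ was chosen small enough, it follows that $z'\in L_\xi$. So $z\perp\Pi_\xi$, which proves the claim.

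Apply the claim repeatedly to finitely many $[\mathfrak k,\xi]$-invariant equations of $C_\xi(\mathcal C)$. This gives a point $s$ with $s+\Pi_\xi\subset C_\xi(\mathcal C)$. Since $C_\xi(\mathcal C)$ is a closed cone, it contains $\Pi_\xi$. ∎

### 3.2 Boundary values are analytic

Put $S'=\ker b_\nu$ and $a_t=\exp t\nu$. Identify $\mathfrak s'$ with $Y$ by $X\mapsto X_{\mathfrak p}$. Let
$$\mathcal B=\{\exp(w)a_t: w\in\mathfrak s'_0,\ |w|\le1,\ -1\le t\le0\}.$$

**Proposition 3.3.** Assume the hypothesis of Theorem 3.1. If $f\in C^\infty(\mathcal B)$ satisfies a system as in (2.1), then $f|_{S'}$ is real analytic near $1$.

*Proof.* Suppose not. Choose a cutoff $\kappa$ on $S'$ with small support, equal to $1$ near $1$.

**Step 1: a psh function.** The FBI criterion ([Sj]; [BCH, Ch. V]) says that $\varphi\in C_c^\infty(\mathbb R^n)$ is analytic near $0$ if and only if, for some $c,C>0$,
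$$\Big|\int\varphi(w)e^{-\tau(i\eta\cdot w+(w-x)^2/2)}dw\Big|\le Ce^{-c\tau}\qquad(|x|<c,\ |\eta|=1,\ \tau\ge1).$$
So there are $\tau_k\to\infty$, $x_k\to0$ and unit vectors $\eta_k\to\eta$ for which this integral, with $\varphi=(\kappa f)\circ\exp$, has modulus at least $e^{-o(\tau_k)}$.

Put $\phi_k(w)=iB(\eta_k,w)+(w-x_k)^2/2$ and
$$G_k(z,t)=\int_{S'}\kappa(s)f(sa_t)\,e^{-\tau_k\phi_k(\log(sz^{-1}))}J(sz^{-1})\,ds .$$
Here $ds$ is right Haar measure, and $J$ is the analytic density with $J\,ds=dw$ in exponential coordinates. The function $G_k$ is holomorphic for $z$ near $1$ in $S'_{\mathbb C}$.

Write $z=\exp(iy)z_0$ with $y$ and $z_0$ real, and $sz_0^{-1}=\exp w$. Then $\log(sz^{-1})=w-iy+O(|w||y|)$, so
$$-\operatorname{Re}\phi_k\le\Psi(z)-|w|^2/4+o(1),\qquad \Psi(z)=-B(\eta,y)+M|y|^2. \tag{3.2}$$

For real $z$, $G_k$ is a superposition of left translates of $\kappa f$. So for $D$ in the system, $DG_k$ is the same transform of $[D,\kappa]f$. This identity persists for complex $z$. Since $[D,\kappa]f$ vanishes near $s=1$, (3.2) gives
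$$|DG_k(z,t)|\le Ce^{-c\tau_k}\qquad(z\text{ near }1,\ -1\le t\le0). \tag{3.3}$$

As $\nu\notin\mathcal C$, some operator $D_0$ of the system, of order $m$ say, has $\sigma(D_0)(\nu)\ne0$. Fix a small $d$ with $0<d<c$, and shrink the neighbourhood of $1$ so that $\Psi<d/4$. Let $u$ be the upper limit of the psh functions
$$u_k(z)=\tau_k^{-1}\log\max_{j<m,\ -d\le t\le0}e^{\tau_kt/2}\,\tau_k^{-j}|\partial_t^jG_k(z,t)| .$$
Then $u\le\Psi$ and $u(1)=0$.

**Step 2: the gradient of $u$.** Suppose $\psi$ touches $u$ at $z_*$, with $u(z_*)>-d/4$. Let $\zeta\in Y$ be $\partial\psi(z_*)$ in the left trivialization, and suppose $|\zeta-i\eta|<d$. We claim that
$$\zeta+\lambda\nu\in\mathcal C\quad\text{for some }\lambda\text{ with }\operatorname{Re}\lambda>0. \tag{3.4}$$

Take $z_k$ from (S), and let $t_k$ attain the maximum defining $u_k(z_k)$. We may assume $t_k\to t_*$. The inequality $u(z_*)\le t_*/2+\Psi(z_*)$ gives $t_*>-d$. Put
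$$g_k(Z,T)=e^{-\tau_k(u_k(z_k)-t_k/2)}\,G_k\big(z_k\exp(Z/\tau_k),\ t_k+T/\tau_k\big).$$
Then $\max_{j<m}|\partial_T^jg_k(0,0)|=1$. By maximality,
$$\max_{j<m}|\partial_T^jg_k(Z,T)|\le\exp\big(\operatorname{Re}B(\zeta,Z)-T/2+o(1)\big).$$
This holds locally uniformly for $Z\in Y$ and $T\le0$. If $t_*<0$, it holds for all real $T$.

By (3.3) for $D_0$ and Cauchy's estimates in $Z$, the derivative $\partial_T^mg_k$ is locally bounded too. So a subsequence of $g_k$ converges together with its first $m-1$ derivatives in $T$. By Liouville's theorem the limit is $e^{B(\zeta,Z)}w(T)$, where $w\ne0$.

At the point $za_t$, an element $X\in\mathfrak s'$ acts on $z$ as $\operatorname{Ad}(a_t)X$, and $\nu$ acts as $\partial_t$. Thus (3.3) gives, for every $D$ in the system,
$$\sigma(D)\big(\zeta'+\nu\,\partial_T\big)w=0,\qquad\zeta'=\zeta\circ\operatorname{Ad}(a_{t_*}).$$
So $w$ is an exponential polynomial, and each exponent $\lambda$ satisfies $\zeta'+\lambda\nu\in\mathcal C$. In particular $\lambda^2=-B(\zeta',\zeta')$, so $\lambda$ is close to $\pm1$ when $d$ is small.

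The bound $|w|\le e^{-T/2}$ for $T\le0$ excludes the exponent near $-1$. If $t_*<0$, the bound for $T\ge0$ excludes the other one, contradicting $w\neq0$. Hence $t_*=0$, and (3.4) follows.

**Step 3: second-order blow-up.** Near $1$ in $G_{\mathbb C}$, write $g=\exp(j(g))\,k(g)$ with $j(g)\in\mathfrak p$ and $k(g)\in K_{\mathbb C}$. Put $\xi=\nu+i\eta$ and $\Phi(g)=B(\xi,j(g))$. Since $[\mathfrak p,\mathfrak p]\subset\mathfrak k$, in the left trivialization
$$d\Phi(g)=\operatorname{Ad}(k(g))^{-1}\xi+O(|j(g)|^2). \tag{3.5}$$

For $x,y\in\mathfrak s_0'$, the Campbell–Hausdorff formula gives
$$j(e^{iy}e^x)=x_{\mathfrak p}+iy_{\mathfrak p}+\tfrac12[x_{\mathfrak k},x_{\mathfrak p}]+i[y_{\mathfrak k},x_{\mathfrak p}]+O(|y|^2)+O\big((|x|+|y|)^3\big).$$
In terms of the root components $x_\alpha$ of $x$, put
$$Q(x)=\tfrac12B(\nu,[x_{\mathfrak k},x_{\mathfrak p}])=\tfrac12\sum_{\alpha>0}\alpha(\nu)\,|(x_\alpha)_{\mathfrak p}|^2 .$$
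This form is as required in §3.1. From $u\le\Psi$ we obtain
$$(u-\operatorname{Re}\Phi)(e^{iy}e^x)\le-Q(x)+B([x_{\mathfrak p},\eta],y_{\mathfrak k})+M'|y|^2+O\big((|x|+|y|)^3\big).$$

This has two consequences. First, $\operatorname{Re}\Phi+M''|\log z|^2$ touches $u$ at $1$, so (3.4) gives $\xi\in\mathcal C$. Second, let $U$ be the upper limit, as $\varepsilon\to0$, of
$$\varepsilon^{-2}(u-\operatorname{Re}\Phi)(\exp\varepsilon Z).$$
Then $U$ is psh on $Y$, vanishes at $0$, and satisfies (3.1).

Suppose $\psi$ touches $U$ at $Z$, and let $s=\partial\psi(Z)$. By (S), along a sequence $\varepsilon\to0$, the function $u$ is touched at points $z_\varepsilon=\exp(\varepsilon Z+o(\varepsilon))$, where $u(z_\varepsilon)\to0$. The gradient there is $d\Phi(z_\varepsilon)|_{\mathfrak s'}+\varepsilon s+o(\varepsilon)$. By (3.4), there are $\mu_\varepsilon\to0$ with
$$d\Phi(z_\varepsilon)+\varepsilon s+\mu_\varepsilon\nu+o(\varepsilon)\in\mathcal C.$$
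Apply $\operatorname{Ad}k(z_\varepsilon)=1+O(\varepsilon)$ and use (3.5). This gives
$$\xi+\varepsilon s+\mu_\varepsilon\nu+o(\varepsilon)\in\mathcal C .$$
This vector is isotropic for $B$, so $\mu_\varepsilon=-\varepsilon B(\xi,s)+o(\varepsilon)$. Hence $\pi(s)\in C_\xi(\mathcal C)$. By Lemma 3.2, $\xi$ is degenerate, a contradiction. ∎

*Proof of Theorem 3.1.* Let $\mathcal E$ be the Fréchet space of $U(\mathfrak s)$-linear maps $\iota:V\to C^\infty(\mathcal B)$. By Proposition 3.3, the Cauchy data $\iota(\nu^jv_i)|_{S'}$ are analytic near $1$. The function $\iota(v_i)$ satisfies an equation for which $S'$ is noncharacteristic. By Cauchy–Kovalevskaya, its Taylor series at $1$ converges.

So $\mathcal E$ is the union over $n$ of the closed, convex, symmetric sets
$$\{\iota:\ |\partial_t^j\iota(v_i)(1)|\le n^{j+1}j!\ \text{ for all }i,j\}.$$
By Baire's theorem one of them is a neighbourhood of $0$.

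Apply this to $\iota_g(v)(s)=v(gs)$. The function $t\mapsto v_i(ga_t)$ is analytic on $\mathbb R$, so it equals its Taylor series on the interval of convergence. We obtain $\delta,C,n'$, independent of $g$, such that
$$\mathbf F(ga_\delta)\le C\max_i\|\iota_g(v_i)\|_{C^{n'}(\mathcal B)}.$$
Choose a compact neighbourhood $\mathcal B'$ of $\mathcal B$ on which $b_\nu\le\delta/2$. By interior elliptic estimates, the right side is at most $C'\sup_{s\in\mathcal B'}\mathbf F(gs)$. Take $A_\nu=a_{-\delta}\mathcal B'$. ∎

## 4. Degenerate nilpotent elements

**Theorem 4.1.** Let $\xi$ be degenerate for $\mathcal N$, and put $\nu=\operatorname{Re}\xi$.

1. $\nu$ lies in a single simple factor of $\mathfrak g_0$.
2. Suppose $\mathfrak g_0$ is simple, $r\ge2$ and $\Sigma\ne G_2$. Then $\Sigma$ is $C_r$ or $BC_r$, and $\nu$ is $K$-conjugate to a positive multiple of the coroot of the highest root.

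*Proof of 1.* Suppose $\nu$ has nonzero components $\nu_1,\nu_2$ in two factors. Let $\xi_1$ be the component of $\xi$ in the first. The form $B(\xi_1,\cdot)$ vanishes on $C_\xi(\mathcal N)$, so $\xi_1=c\xi+l$ with $l\in L_\xi$. Pairing with $\nu_2$ gives $c=0$. Pairing with $\nu_1$ then gives $\nu_1=0$, a contradiction. ∎

The rest of this section proves part 2.

### 4.1 Normalization and two lemmas

The centralizer of $\mathfrak g^\xi\cap\mathfrak g^{\bar\xi}$ is real and contains $\xi$. By [KR] it contains an $\mathfrak{sl}_2$-triple $(h,e,f)$ with $e=\xi$, $h\in\mathfrak k$ and $f\in\mathfrak p$. Let $\mathfrak d$ be its span and $\mathfrak l=\mathfrak g^{\mathfrak d}$. Then $L_\xi\subset\mathfrak l$. For $i>0$ put
$$W_i=\{y\in\mathfrak g^f:[h,y]=-iy,\ B(e,y)=0\},\qquad E_i=W_i\cap\mathfrak p .$$
Let $W=\bigoplus W_i$ and $E=\bigoplus E_i$, so that $\mathfrak g^f=\mathfrak l\oplus\mathbb Cf\oplus W$. Degeneracy implies
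$$E\subset C_e(\mathcal N). \tag{4.1}$$

Condition (4.1) is invariant under $K_{\mathbb C}$-conjugation of the triple. By [Se] we may therefore assume $f=\bar e$. Put $A=e+f\in\mathfrak p_0$.

On $W_i$, the map $y\mapsto(\operatorname{ad}f)^i\bar y/i!$ is a real structure commuting with $\mathfrak l_0$. It preserves $E_i$ when $i$ is even.

**Lemma 4.2.** If $j$ is maximal with $E_j\ne0$, then $e+E_j\subset\mathcal N$.

*Proof.* Let $y\in E_j$. By (4.1) there are nilpotent elements $e+\varepsilon(y+o(1))$ with $\varepsilon\to0$. Since $\mathfrak p=[\mathfrak k,e]\oplus\mathfrak p^f$, we may conjugate them into $e+\mathfrak p^f$ without changing this form. They are $B$-isotropic, so their $f$-component is $O(\varepsilon^2)$. Apply $t^2\operatorname{Ad}(t^{-h})$ with $t^{j+2}\varepsilon=1$. The resulting nilpotent elements converge to $e+y$. ∎

**Lemma 4.3.** Let $\mathfrak g'\supset\mathfrak d$ be a real subalgebra, and suppose $E'=E\cap\mathfrak g'$ lies in $C_e(\mathcal N\cap\mathfrak g')$. Then each $y\in E'$ commutes with an abelian subspace of $\mathfrak l\cap\mathfrak p\cap\mathfrak g'$ of dimension $\operatorname{rk}\mathfrak g'-1$.

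*Proof.* The conclusion is a closed condition on $y$, so we may take $y$ general. Consider the closure of
$$\{(\varepsilon,v):\varepsilon\ne0,\ e+\varepsilon v\in\mathcal N\cap\mathfrak g'\}.$$
In it, choose an irreducible subvariety of dimension $\dim E'+1$ that contains $\{0\}\times E'$ and on which $\varepsilon\not\equiv0$. Normalizing it gives, near a general point of $E'$, a holomorphic family
$$x(s,y)=e+s^m(y+O(s))\in\mathcal N\cap\mathfrak g'.$$

There are finitely many nilpotent orbits in $\mathfrak p\cap\mathfrak g'$, so near a general $(s,y)$ this family stays in one orbit. There $(\mathfrak p\cap\mathfrak g')^x$ is orthogonal to the image of $\partial x/\partial y$. This centralizer contains an abelian subspace of dimension $\operatorname{rk}\mathfrak g'$, because regular semisimple elements are dense.

Let $s\to0$ and take a limit $\mathfrak c$ of these subspaces. It is abelian, commutes with $e$, and is orthogonal to $E'$. Hence $\mathfrak c\subset\mathbb Ce+\mathfrak l$.

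Let $z\in\mathfrak c\cap\mathfrak l$. We have $[z_k,e+\varepsilon_ky_k]=0$ with $z_k\to z$ and $y_k\to y$. So $[z_k,y_k]\in[e,\mathfrak g]$, and in the limit $[z,y]\in[e,\mathfrak g]\cap\mathfrak g^f=0$. ∎

### 4.2 There are no even weights

**Proposition 4.4.** $E_i=0$ for every even $i$.

*Proof.* Suppose $y_0\in E_i$ is nonzero and fixed by the real structure, with $i$ even. The algebra $\mathfrak b$ generated by $\mathfrak d$ and $y_0$ is real and perfect, hence semisimple. The $\mathfrak d$-module generated by $y_0$ contains a nonzero vector of $\mathfrak p$ commuting with $A$. So $\operatorname{rk}\mathfrak b\ge2$.

**(a) A slice.** Consider those $y\in E$ for which $\mathfrak l^y$ is real and commutes with $\mathfrak b$. The vector $y_0$ is one of them. Choose $y$ with $\mathfrak l'=\mathfrak l^y$ of minimal dimension. Let $W'$ be the Hermitian orthogonal complement of $[\mathfrak l,y]$ in $W$. It is stable under $\mathfrak l'$ and $\theta$. We claim:

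> $(*)$ If $w\in W'\cap\mathfrak p$ and $\langle[X,w],w\rangle=0$ for all $X\in\mathfrak l'\cap\mathfrak k$, then $[\mathfrak l',w]=0$.

The hypothesis holds automatically for $X\in\mathfrak l'\cap\mathfrak p$. Hence $|[X,w]|=|[\theta\bar X,w]|$ for all $X\in\mathfrak l'$, and $(\mathfrak l')^w$ is real. Projection onto $[\mathfrak l,y]$ shows that $\mathfrak l^{y+tw}=(\mathfrak l')^w$ for small $t\neq0$. Minimality now gives $(*)$.

We also have
$$\mathfrak p=[\mathfrak k,e]+[\mathfrak k^e,y]+T,\qquad T=(\mathfrak l'\cap\mathfrak p)+(W'\cap\mathfrak p)+\mathbb Cf. \tag{4.2}$$
Indeed, let $z\in\mathfrak p$ be orthogonal to the right side. Then $z\in\mathfrak p^e$ and $z\perp E+\mathbb Cf$, so $z\in\mathfrak l$. Next, $[z,y]\in\mathfrak k^f$ is orthogonal to $\mathfrak k^e$, so it vanishes. Thus $z\in\mathfrak l'\cap\mathfrak p$, which forces $z=0$.

Fix a small $\varepsilon_0\ne0$ and put $x=e+\varepsilon_0y$. Then (4.2) gives
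$$\mathfrak p=[\mathfrak k,x]+T. \tag{4.3}$$

**(b) Weights on the slice.** Let $\mathfrak a'_0$ be maximal abelian in $\mathfrak l'\cap\mathfrak p_0$, and let $\mathfrak m'$ be its centralizer in $\mathfrak l'\cap\mathfrak k$. We claim that if $\beta\ne0$ is a weight of $\mathfrak a'$ on $W'$, then $2\beta$ is a root of $\mathfrak l'$.

As $\mathfrak l'$-modules, $W\cong W'\oplus\mathfrak l/\mathfrak l'$. Both $W$ and $\mathfrak l/\mathfrak l'$ are complexifications of real representations. So the $\beta$-weight space of $W'$ is the complexification of an orthogonal representation of $\mathfrak m'_0$. It therefore contains $w\ne0$ with $\langle[\mathfrak m',w],w\rangle=0$.

If $2\beta$ is not a root, orthogonality of weight spaces shows that $w-\theta w$ satisfies the hypothesis of $(*)$. But $\mathfrak a'$ does not kill $w-\theta w$. This proves the claim.

**(c) The algebra $\mathfrak l'$ has a simple ideal of type $C_n$ with $n\ge2$, or of type $BC_n$.** Here ideals are complexified ideals of $\mathfrak l'_0$, and types refer to restricted roots.

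Let $\mathfrak l_1$ be the sum of the noncompact simple ideals that act trivially on $W'$. Put $\mathfrak g'=\mathfrak g^{\mathfrak l_1}$, so that $T\subset\mathfrak l_1\oplus\mathfrak g'$. Consider the map
$$(\varepsilon,\kappa_1,\kappa_2,v)\mapsto\varepsilon^{-1}\big(\operatorname{Ad}(\exp(\varepsilon\kappa_1)\exp\kappa_2)(e+\varepsilon v)-e\big),$$
where $\kappa_1\in\mathfrak k$, $\kappa_2\in\mathfrak k^e$ and $v\in(\mathfrak l_1\oplus\mathfrak g')\cap\mathfrak p$. It is holomorphic across $\varepsilon=0$. By (4.2) it is a submersion in $(\kappa_1,\kappa_2,v)$ near $(0,0,0,y)$.

So for $y'\in E\cap\mathfrak g'$ near $y$, the nilpotent elements $e+\varepsilon(y'+o(1))$ given by (4.1) may be taken in $\mathfrak l_1\oplus\mathfrak g'$. Their projections to $\mathfrak g'$ are nilpotent. By Zariski density, $E\cap\mathfrak g'\subset C_e(\mathcal N\cap\mathfrak g')$.

Since $\mathfrak g'\supset\mathfrak b\oplus(\mathfrak l'\cap\mathfrak g')$, Lemma 4.3 gives an abelian subspace of $\mathfrak l'\cap\mathfrak g'\cap\mathfrak p$ of dimension greater than $\operatorname{rk}(\mathfrak l'\cap\mathfrak g')$. Hence some noncompact simple ideal $\mathfrak l_2$ acts nontrivially on $W'$ and has an abelian subspace of $\mathfrak l_2\cap\mathfrak p$ of dimension greater than $\operatorname{rk}\mathfrak l_2$.

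The second property excludes $\mathfrak{so}(1,n)$, that is, type $A_1$. By the first property and (b), half of some root of $\mathfrak l_2$ lies in its weight lattice. This forces type $C_n$ or $BC_n$.

**(d) The roots of $\mathfrak l_2$ are roots of $\mathfrak g$.** Let $\mathfrak l_{nc}$ be the sum of all noncompact simple ideals of $\mathfrak l'$, and let $\mathfrak z$ be its centralizer in $\mathfrak g$. Take $\mathfrak a'$-invariants in (4.3). Since $\operatorname{rk}\mathfrak g^{\mathfrak a'}=r$, the affine space
$$\mathcal A=x+\mathfrak a'+\big((W')^{\mathfrak a'}\cap\mathfrak p\big)+\mathbb Cf$$
maps dominantly to $\mathfrak p/\!/K_{\mathbb C}$.

The connected group with Lie algebra $\mathfrak m'$ fixes $x$, $\mathfrak a'$ and $f$. Each of its orbit closures in $(W')^{\mathfrak a'}\cap\mathfrak p$ contains a vector of minimal norm. By $(*)$, such a vector lies in $\mathfrak z$. So $\mathcal A\cap(\mathfrak z+\mathfrak a')$ also maps dominantly, and $\operatorname{rk}\mathfrak z+\operatorname{rk}\mathfrak l_{nc}=r$.

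Thus $\mathfrak z\oplus\mathfrak l_{nc}$ contains a maximal abelian subspace of $\mathfrak p_0$, and with respect to it the roots of $\mathfrak l_2$ are roots of $\mathfrak g$.

It follows that $\Sigma$ contains $C_2$ or $BC_1$. Also $r\ge\operatorname{rk}\mathfrak l_2+2$. So $\Sigma$ is $F_4$, or $B_r$ or $C_r$ with $r\ge4$, or $BC_r$ with $r\ge3$. In all but the first case $\mathfrak g_0$ is classical. We show next that in each case the integer $j$ of Lemma 4.2 equals $2$.

**(e) Type $F_4$.** In standard coordinates we may assume that the roots of $\mathfrak l_2$ span $\langle\epsilon_3,\epsilon_4\rangle$. Then $\mathfrak a'\subset\mathfrak l_2=\mathfrak l_{nc}$. By (b), the weight $\epsilon_3$ does not occur in $W'$.

Consider $\operatorname{ad}x$ on the $\epsilon_3$-weight space of $\mathfrak a'$ in $\mathfrak g$. By (4.3), its cokernel has dimension at most $\dim(\mathfrak l_2)_{\epsilon_3}$. On the other hand, $x\in\mathfrak z\cap\mathfrak p$ is a limit of semisimple elements of $\mathfrak z\cap\mathfrak p$. So the kernel has dimension at least that of the root space $\mathfrak g_{\epsilon_3}$. Hence $\mathfrak g_{\epsilon_3}\subset\mathfrak l_2$.

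No nonzero real vector in $\mathfrak g_{\epsilon_1}$ or $\mathfrak g_{\epsilon_2}$ centralizes $\mathfrak g_{\epsilon_3}$. So the roots of $\mathfrak z$ lie among $\pm\epsilon_1\pm\epsilon_2$. Since $\mathfrak d\subset\mathfrak z$, the element $A$ is conjugate to $(1,\pm1,0,0)$ or $(2,0,0,0)$. Its eigenvalues on $\mathfrak g$ are then at most $2$, so $j=2$.

**(f) Classical types $B$, $C$, $BC$.** Use the standard matrix realization, taking one copy for each factor of $\mathfrak g$ when $\mathfrak g_0$ is complex. Then $\mathfrak p$ is closed under cubing, and $q(v)=\operatorname{tr}v^4$ vanishes on $\mathcal N$.

By (4.1), $\operatorname{tr}(e^3E)=0$. Since $e^3\in\mathfrak p^e$ has weight $6$, this gives $e^3=0$. So $dq(e)=0$, and the quadratic Taylor term $q_2$ of $q$ at $e$ vanishes on $E$.

Suppose $e$ has Jordan blocks of both sizes $2$ and $3$. Split $f=f_2+f_3$ and $h=h_2+h_3$ accordingly. Choose real $(a,b)\ne0$ with $v=af_2+bf_3\in E_2$. Then
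$$q_2(v)=a^2\operatorname{tr}h_2^4+b^2\operatorname{tr}h_3^4>0,$$
a contradiction. So either all weights are at most $2$, or all weights are even and at most $4$.

Suppose $E_4\ne0$. For $v\in E_4$, the operator $(e+v)^3$ acts as $e^2v$ on the weight $2$ space of the standard representation. The form
$$\operatorname{tr}\big((e^2v)^2\big)=\tfrac16\operatorname{tr}\big(v\cdot(\operatorname{ad}e)^4v\big)$$
is nondegenerate on $E_4$. So some $e+v$ is not nilpotent, contrary to Lemma 4.2. Thus $j=2$.

**(g) The contradiction.** Let $\mathfrak g''$ be the sum of the $h$-weight spaces of $\mathfrak k$ with weight $\equiv0\pmod 4$ and those of $\mathfrak p$ with weight $\equiv2\pmod4$. It is a real subalgebra containing $\mathfrak b$. So its nilpotent cone has codimension at least $2$ in $\mathfrak g''\cap\mathfrak p$.

Since $j=2$, the transversal slice at $e$ in $\mathfrak g''\cap\mathfrak p$ is $e+\mathbb Cf+E_2$. By Lemma 4.2, the hyperplane $e+E_2$ in this slice consists of nilpotent elements. This contradicts the codimension bound. ∎

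### 4.3 End of the proof of Theorem 4.1

Decompose $\mathfrak g$ into $\theta$-stable irreducible $\mathfrak d$-modules. Such a module contains an $A$-invariant vector exactly when its weights are even. That vector has the same $\theta$-sign as the lowest weight vector. So Proposition 4.4 gives $\mathfrak p^A=\mathbb CA\oplus(\mathfrak l\cap\mathfrak p)$.

Choose a maximal abelian subspace $\mathbb RA\oplus\mathfrak a''_0$ of $\mathfrak p_0$ with $\mathfrak a''\subset\mathfrak l$. A real vector $X\in\mathfrak d$ with $[A,X]=2X$ is then a root vector. Its root $\alpha$ satisfies $A=\alpha^\vee$.

Suppose a root $\beta\notin\mathbb R\alpha$ had $\beta(A)=2$. The weight space of $\beta|_{\mathfrak a''}\ne0$ is a $\mathfrak d$-module. It would contain a lowest weight vector $w$ of nonzero even weight, and $w-\theta w\in E$ would contradict Proposition 4.4. So no such $\beta$ exists. Since $\Sigma\ne G_2$, this forces $\alpha$ to be a root of maximal length. All eigenvalues of $A$ are then at most $2$, and $E=E_1$.

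Suppose $\Sigma$ is not $C_r$ or $BC_r$. Then some long root $\beta$ has $\beta(\alpha^\vee)=1$. By the Serre relations, $\mathfrak d_0$ together with a real vector of $\mathfrak g_\beta$ and its $\theta$-image generates a copy of $\mathfrak{sl}_3(\mathbb R)$.

In this copy, $e=uu^t$ for an isotropic vector $u\in\mathbb C^3$. Let $w\ne0$ be a real vector orthogonal to $u$, and put $y=\bar uw^t+w\bar u^t\in E_1$. Then
$$\operatorname{tr}(e+y)^3=3(\bar u^tu)^2\,w^tw\ne0,$$
contrary to Lemma 4.2. So $\Sigma$ is $C_r$ or $BC_r$.

Finally, $e$ spans the top $h$-weight space of $\mathfrak p$. The line $\mathbb Ce$ is therefore stabilized by a parabolic subgroup of $K_{\mathbb C}$, and $\exp(i\mathbb Rh)\subset K$ rotates it. Hence $K_{\mathbb C}\,e=\mathbb R_{>0}\operatorname{Ad}(K)e$. Since $\operatorname{Re}e=\alpha^\vee/2$, the theorem follows. ∎

## 5. Proofs of Theorem A(1) and Theorem B

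Choose $K$ and the Iwasawa decomposition so that $\mathfrak a_0$ contains the Lie algebra $\mathfrak a_{\mathbb Q}$ of a maximal $\mathbb Q$-split torus, with compatible orderings. Let $\mathfrak a_{\mathbb Q}^+$ be the closed rational chamber.

**Proposition 5.1.** Let $V_0\subset C^\infty(\Gamma\backslash G)$ be as in Section 2. Suppose that no degenerate point of $\mathcal C$ has real part in $\mathfrak a^+_{\mathbb Q}$. Then $\mathbf F$ has moderate growth.

*Proof.* The condition $b_\nu<0$ on a compact set is open in $\nu$. So Theorem 3.1 and compactness give $\delta>0$, a constant $C$ and a compact set $\Omega\subset S$ such that, for every unit vector $\nu\in\mathfrak a_{\mathbb Q}^+$,
$$\mathbf F(g)\le C\sup\{\mathbf F(gs):s\in\Omega,\ b_\nu(s)\le-\delta\}. \tag{5.1}$$

Let $\Lambda\subset\mathfrak g_{\mathbb Q}$ be a $\Gamma$-stable lattice, and let $n=\dim\mathfrak g$. Put
$$d_i(g)=-\log\min_{0\ne v\in\wedge^i\Lambda}|\operatorname{Ad}(g)^{-1}v|,\qquad\Xi(g)^2=\sum_{i=1}^n\big(d_i(g)-d_{i-1}(g)\big)^2 .$$
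These are functions on $\Gamma\backslash G/K$, and $\Xi(g)=O(1+\log\|g\|)$.

By reduction theory [Bo], each point of $\Gamma\backslash G/K$ has a representative $g=q\exp(H)s_0$. Here $q$ lies in a finite set of rational elements, $H\in\mathfrak a_{\mathbb Q}^+$, and $s_0$ lies in a compact subset of $S$.

Let $w_1\ge\dots\ge w_n$ be the eigenvalues of $\operatorname{ad}H$. The lattice $\operatorname{Ad}(q)^{-1}\Lambda$ is commensurable with a lattice graded by the weights of $\mathfrak a_{\mathbb Q}$. Therefore
$$d_i(g)=w_1+\dots+w_i+O(1),\qquad \Xi(g)=|H|+O(1).$$
In particular, $\Xi$ is proper.

For $s\in\Omega$ put $\Delta_i=d_i(gs)-d_i(g)$, which is $O(1)$. When $w_i>w_{i+1}$, the sum of the eigenspaces for $w_1,\dots,w_i$ is rational and $S$-stable. Let $\chi_i(s)$ be the logarithm of the determinant of $\operatorname{Ad}s$ on it.

If $w_i-w_{i+1}$ exceeds a fixed constant, the top exterior power of this space realizes the minimum at both $g$ and $gs$. In that case $\Delta_i=\chi_i(s)$. Summing by parts,
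$$\Xi(gs)^2-\Xi(g)^2=2\sum_{i<n}(w_i-w_{i+1})\Delta_i+O(1)=2\sum_{i<n}(w_i-w_{i+1})\chi_i(s)+O(1)=2b_H(s)+O(1).$$

Apply (5.1) with $\nu=H/|H|$. Once $\Xi(g)$ is large, we get
$$\mathbf F(g)\le C\sup\{\mathbf F(g'):\Xi(g')\le\Xi(g)-\delta/2\}.$$
Iteration gives $\mathbf F\le C'e^{c\,\Xi}$, which is moderate growth. ∎

**Proof of Theorem A(1).** Suppose that $\nu\in\mathfrak a^+_{\mathbb Q}$ is the real part of a degenerate element. The group $\mathbf G$ is a restriction of scalars of an absolutely simple group, so $\nu$ has a nonzero component in every simple factor of $\mathfrak g_0$. By Theorem 4.1(1), $G$ is simple.

By Theorem 4.1(2), either $\Sigma=G_2$, or $\Sigma$ is $C_r$ or $BC_r$ and the dominant vector $\nu$ is a multiple of the coroot of the highest root. The parabolic subgroup defined by $\nu\in\mathfrak a_{\mathbb Q}$ is rational. So $\Gamma$ is exceptional in either case. For nonexceptional $\Gamma$, Proposition 5.1 therefore applies. ∎

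**Proof of Theorem B.** Here $\mathfrak p=\mathbb C^2\otimes W_J$ for a symplectic space $W_J$. The symbol of the Schmid operator at $\xi$ is the contraction
$$\operatorname{Sym}^{2\ell}\mathbb C^2\to\operatorname{Sym}^{2\ell-1}\mathbb C^2\otimes W_J.$$
If $\xi$ has tensor rank $2$, both partial derivatives of any polynomial in the kernel vanish, so the symbol is injective.

Let $V_0$ be spanned by the coefficients of $F$. Its associated variety thus lies in the cone $\mathcal C'$ of pure tensors, which are nilpotent. If $G$ is not of type $G_2$, then $\Sigma$ is $B_3$, $D_4$, $B_4$ or $F_4$, and Theorem 4.1 shows there are no degenerate points.

For $G_2$ we have $\dim W_J=4$. The cone $\mathcal C'$ is smooth at $\xi=u\otimes w$. Its conormal space there is $u\otimes w^\perp$, a three-dimensional space of nilpotent elements.

If $\xi$ were degenerate, this space would lie in $\mathbb C\xi+L_\xi$. Then $\mathfrak p^{\operatorname{Re}\xi}$ would contain a plane of nilpotent elements. But the centralizer of $\operatorname{Re}\xi$ in $\mathfrak g_0$ is abelian or $\mathfrak{gl}_2(\mathbb R)$, and in these cases there is no such plane. So Proposition 5.1 applies in every case. ∎

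## 6. Proof of Theorem A(2)

We may assume that $G$ is adjoint. Let $A$ be the coroot of the highest root in types $C_r$ and $BC_r$, and of the highest short root in type $G_2$. Let $\mathfrak g(i)$ be the eigenspaces of $A$ in $\mathfrak g_0$, and put $a_t=\exp tA$.

In this section $P=M\{a_t\}N$ is the Langlands decomposition of the maximal parabolic subgroup defined by $A$. Thus $\mathfrak n_0=\mathfrak g(1)\oplus\mathfrak g(2)\oplus\mathfrak g(3)$, where $\mathfrak g(3)=0$ outside type $G_2$. Since $\Gamma$ is exceptional, we can arrange that $P$ and the grading are defined over $\mathbb Q$. For $G_2$ this uses the fact that isotropic groups of that type are split.

A nonzero rational linear form on $\mathfrak g(2)$ makes $W=\mathfrak g(1)$ symplectic, and maps $N$ onto the Heisenberg group of $W$. By the classification of real forms there are two cases:

- **(a)** $G/K$ is Hermitian or $G$ is split $G_2$. Then $\dim\mathfrak g(2)=1$.
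- **(b)** $\mathfrak g_0$ is $\mathfrak{sp}_{2r}(\mathbb C)$, $\mathfrak g_2(\mathbb C)$ or $\mathfrak{sp}(p,q)$.

**Lemma 6.1.** There exist:

- a subgroup $\Gamma'\subset\Gamma$ of finite index, equal to $\Gamma$ in case (a);
- a closed subgroup $R=M_1N$ containing $\Gamma'\cap P$, with $M=M_1(K\cap M)$;
- a smooth Fréchet representation $(\rho,\mathcal S)\neq0$ of $R$, of moderate growth;
- a continuous $(\Gamma'\cap P)$-invariant functional $\vartheta$ on $\mathcal S$.

They can be chosen so that:

1. Each type of $K_1=K\cap M_1$ has finite multiplicity in $\mathcal S$.
2. $\mathfrak g(3)$ acts by zero, and $\sum\rho(Z_i)^2$ is a negative scalar for an orthonormal basis $Z_i$ of $\mathfrak g(2)$.
3. For every $v\ne0$, the function $\vartheta(\rho(\cdot)v)$ is nonzero.

*Proof.* It suffices to obtain 1 and 2 with $\vartheta\ne0$. We then divide by the closed subrepresentation of vectors for which the function in 3 vanishes. Let $\omega$ be the Schrödinger–Weil representation attached to $W$, with its theta functional [We].

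*Case (a).* Some $Z_M\in\mathfrak k_0\cap\mathfrak m_0$ acts on $W$ with definite Hamiltonian. For $G_2$ this is clear, since $M^0=SL(W)$.

In the Hermitian case, let $Z$ span the centre of $\mathfrak k_0$ and let $X$ span $\mathfrak g(2)$. The $\mathfrak{sl}_2$ of the highest root is holomorphically embedded, so $Z_M=Z-c(X+\theta X)$ centralizes it for some $c\ne0$. For $u\in W$, the identity $[Z,u+\theta u]=0$ gives $[Z_M,u]=-c[X,\theta u]$. Moreover
$$B(\theta X,[u,[X,\theta u]])=-|[X,\theta u]|^2,$$
which is definite in $u$.

Thus $Z_M$ acts as a harmonic oscillator, with finite multiplicities, in every tensor power of $\omega$.

The representation $\omega\otimes\omega$ descends to $M^0N$. The square $\vartheta_0$ of the theta functional is invariant under a subgroup of finite index, say $d$, in $\Gamma\cap M^0N$. The product of the $d$ translates of $\vartheta_0$ is a nonzero invariant polynomial. Its polarization is a nonzero invariant functional on $\omega^{\otimes2d}$. Now induce from $M^0N$ to $R=(\Gamma\cap P)M^0N$, in which it has finite index, and sum the functional over the cosets.

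*Case (b).* Take $M_1$ to be the normal rational subgroup $Sp_{2r-2}(\mathbb C)$, $SL_2(\mathbb C)$ or $Sp(p-1,q-1)$ of $M$, respectively. It is simply connected, so $\omega$ is a representation of $R=M_1N$.

Here $K_1=Sp(a)\times Sp(b)$, possibly with $b=0$, acts on $W=\mathbb H^a\oplus\mathbb H^b$. The Fock space $\operatorname{Sym}(\mathbb C^{2a})\otimes\operatorname{Sym}(\mathbb C^{2b})$ is multiplicity free, which gives property 1.

To find $\Gamma'$, pass to the simply connected form of $\mathbf G$. Its adelic group has a double cover, split over the rational points, which restricts on $\mathbf M_1(\mathbb A)$ to the pullback of Weil's cover of $Sp(W)(\mathbb A)$, with the same rational splitting. Indeed:

- In the classical cases, pull back Weil's cover through the standard module, viewed as a symplectic space over $\mathbb Q$. This module contains $W$ as an orthogonal summand, and $\mathbf M_1$ acts trivially on the complement.
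- For $G_2$ over an imaginary quadratic field $k$, use Matsumoto's double cover [Mat]. It restricts to the metaplectic cover on the long root subgroup $\mathbf M_1=SL_2$. The rational splittings agree because $SL_2(k)$ is perfect.

The cover splits over the real group, which is simply connected. Let $\Gamma'$ consist of the rational points whose finite component lies in a small compact open subgroup $\mathcal U$ of the finite-adelic cover. This group is arithmetic, though it need not be a congruence subgroup.

For small $\mathcal U$, the image of $\Gamma'$ lies in $\Gamma$. Also $\Gamma'\cap P\subset R$, because $M/M_1$ is compact. Fix a finite-adelic Schwartz function with nonzero theta functional $\vartheta$. Once $\mathcal U$ is small enough, this function is fixed by the finite components of $\Gamma'\cap P$. Then $\vartheta$ is $(\Gamma'\cap P)$-invariant. ∎

### 6.1 A growing solution

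Choose a finite-dimensional representation $\tau$ of $K$ such that $\mathcal V=(\mathcal S\otimes\tau)^{K_1}\ne0$. By property 1, $\dim\mathcal V<\infty$. Since $G=R\{a_t\}K$, the smooth functions $f:G\to\mathcal S\otimes\tau$ with
$$f(xgk)=\big(\rho(x)\otimes\tau(k)^{-1}\big)f(g)\qquad(x\in R,\ k\in K)$$
correspond to the smooth functions $f(t)=f(a_t)$ with values in $\mathcal V$. The algebra $Z(\mathfrak g)$ preserves this space.

Let $X_j$ be a graded orthonormal basis of $\mathfrak n_0$. The Casimir element has the form
$$cA^2+c'A+\Omega_{\mathfrak m}+2\sum X_j^2-2\sum X_j(X_j+\theta X_j),\qquad c>0 .$$
At $a_t$, an element $X\in\mathfrak g(i)$ acts by $e^{it}\rho(X)$, where $i$ denotes the degree. The term $\Omega_{\mathfrak m}$ acts independently of $t$. By property 2, the eigenvalue equation for the Casimir is
$$f''+bf'+\Big(\sum_{n=0}^3e^{nt}C_n-\mu^2e^{4t}\Big)f=\lambda f, \tag{6.1}$$
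with $b\in\mathbb R$, $\mu>0$ and $C_n\in\operatorname{End}\mathcal V$. Its solution space is finite-dimensional and $Z(\mathfrak g)$-stable. Hence every solution is $Z(\mathfrak g)$-finite.

Take $\lambda$ large and positive. Choose an eigenvector $C_0v_0=c_0v_0$, and let $s$ be the root of $s^2+bs+c_0=\lambda$ with large real part. The Frobenius method gives a solution
$$f(t)=e^{st}\sum_{n\ge0}e^{nt}v_n$$
on all of $\mathbb R$, because $n(2s+n+b)+C_0-c_0$ is invertible for $n\ge1$.

For large $\lambda$, the function $q=|f|^2$ satisfies $q''+bq'\ge\mu^2e^{4t}q$. Also $e^{bt}q'\to0$ as $t\to-\infty$, so $q'>0$. The quotient $p=q'/q$ satisfies $p'\ge\mu^2e^{4t}-p^2-bp$. Consequently
$$|f|\text{ is increasing},\qquad(\log|f|)'\to\infty\quad(t\to+\infty). \tag{6.2}$$

### 6.2 The Poincaré series

Put $\varphi=(\vartheta\otimes1)f$ and
$$F(g)=\sum_{\gamma\in(\Gamma'\cap P)\backslash\Gamma'}\varphi(\gamma g).$$
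Write $g=n\,m(g)\,a_{t(g)}k$. Below, the exponents $c$ may change from line to line, but they do not depend on $\lambda$.

Let $\Lambda$ be as in Section 5. Let $v_N$ generate the top exterior power of $\Lambda\cap\mathfrak n_0$, and put $\Delta=\operatorname{tr}(\operatorname{ad}A|_{\mathfrak n})$. Then
$$|\operatorname{Ad}(g)^{-1}v_N|=e^{-\Delta t(g)}|v_N| .$$
Distinct cosets $\gamma$ give distinct lattice vectors $\operatorname{Ad}(\gamma)^{-1}v_N$. So for a fixed large $\sigma$,
$$\sum_\gamma e^{\sigma t(\gamma g)}\le C\|g\|^c. \tag{6.3}$$

Let $\operatorname{ht}(m)$ be the infimum of $\|\delta m\|$ over $\delta$ in the projection of $\Gamma'\cap P$ to $M$. Invariance of $\vartheta$ and moderate growth of $\rho$ give
$$|\varphi(g)|\le C\operatorname{ht}(m(g))^c\,|f(t(g))|.$$

Now let $m=m(\gamma g)$ and $t=t(\gamma g)$. For $0\ne v\in\Lambda\cap\mathfrak m_0$,
$$e^{-\Delta t}|v_N|\,|\operatorname{Ad}(m)^{-1}v|=|\operatorname{Ad}(\gamma g)^{-1}(v\wedge v_N)|\ge C^{-1}\|g\|^{-c}.$$
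Since $M$ has compact centre, reduction theory bounds $\operatorname{ht}(m)$ by a negative power of the shortest length in $\operatorname{Ad}(m)^{-1}(\Lambda\cap\mathfrak m_0)$. Hence
$$|\varphi(\gamma g)|\le C\|g\|^ce^{-ct}|f(t)|.$$

Choose $\lambda$ so large that $\operatorname{Re}s>\sigma+c$. With (6.2) and (6.3) we obtain, for $T\ge0$,
$$\sum_{t(\gamma g)\le T}|\varphi(\gamma g)|\le C\|g\|^c\,|f(T)|. \tag{6.4}$$
For $g$ in a compact set, $t(\gamma g)$ is bounded above. So the series converges locally uniformly. By elliptic regularity, the coefficients of $F$ are smooth, $K$-finite, $Z(\mathfrak g)$-finite functions on $\Gamma'\backslash G$.

It remains to bound $F$ from below. By property 3 and $\dim\mathcal V<\infty$, there are finitely many $x_i\in R$ with
$$\max_i|\varphi(x_ia_t)|\ge C^{-1}|f(t)|.$$

If $\gamma\notin P$, then $\operatorname{Ad}(\gamma)^{-1}v_N$ is a nonzero lattice vector modulo $\mathbb Rv_N$. The weights of $A$ on that quotient are at most $\Delta-1$. Therefore $t(\gamma x_ia_t)\le(1-1/\Delta)t+C$ for $t\ge0$. By (6.4),
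$$\max_i|F(x_ia_t)|\ge C^{-1}|f(t)|-Ce^{ct}\,\big|f\big((1-1/\Delta)t+C\big)\big| .$$
By (6.2), the right side grows faster than every power of $e^t$. So $F$ does not have moderate growth. ∎
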